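# Long-time dynamics of small hollow vortices and the point vortex limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hollow vortex is a cavity of uniform pressure in a planar irrotational perfect fluid, with a nonzero circulation around it. Steady and self-similar configurations of point vortices are known to be limits of hollow vortices. We prove the corresponding statement for the Cauchy problem. If $N$ cavities are initially discs with radii of order $\varepsilon$, with arbitrary nonzero circulations and arbitrary velocities, then the solution of the free boundary Euler equations exists on any time interval on which the point vortex system has no collision, and follows that system with an error $O(\varepsilon^2)$. For well-prepared data the solution exists during a time of order $\varepsilon^{-1}|\log\varepsilon|$, as long as the cavities stay apart. Its distance to the circular state grows at most like $e^{C\varepsilon t}$, and such a growth does occur for a translating pair.

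To prove these results we map the exterior of each cavity conformally onto the exterior of a disc. This gives $N$ quasilinear wave systems, coupled through small holomorphic fields. After a modulation of the unknowns, the system takes a normal form whose only dangerous terms at the leading orders couple the gyrations of different cavities. These terms contribute an exact time derivative to the energy balance, which leads to uniform estimates.

**Contents.** 1. Introduction. 2. Main results. 3. Comments and organization of the paper. 4. Case of one cavity in a given field. 5. Asymptotic expansion of the external fields. 6. Lifespan: Proof of Theorem 2.2. 7. Convergence to the point vortex system: Proof of Theorem 2.3. 8. Instability of a pair: Proof of Theorem 2.4. 9. Proof of the normal form and of Theorem 2.1.

## 1 Introduction

The point vortices of Helmholtz and Kirchhoff are not solutions of the Euler equations. To justify the model one gives each vortex a core of size $\varepsilon$ and lets $\varepsilon$ tend to $0$. When the cores are made of rotational fluid, convergence was proved by Marchioro and Pulvirenti [13]; see [6] for a finer description and [14] for long times. When they are rigid bodies, it was proved by Glass, Munnier and Sueur [8] and by Glass and Sueur [9].

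A third classical possibility, which goes back at least to Pocklington [16], is that the cores are empty. Many steady configurations of such hollow vortices have been found, see for instance [1, 5, 12, 20]. Chen, Walsh and Wheeler proved that non-degenerate steady configurations of point vortices are limits of hollow vortices [3], and obtained the same conclusion for self-similar collapses, with imploding cores [4]. For the Cauchy problem, local well-posedness follows from the methods of Shatah and Zeng [18], as explained in [19]. To our knowledge, neither a lifespan independent of $\varepsilon$ nor the convergence to a general motion of point vortices has been established. The purpose of this paper is to prove both.

Here the existence of the solution is itself the main issue. The boundary of each cavity obeys a quasilinear system of water wave type whose natural time scale is $\varepsilon^2$. The other vortices deform it by a relative amount $\varepsilon^2$, and a cavity which does not start with the velocity of the ambient flow gyrates with a relative amplitude $\varepsilon$. In the latter case the usual energy estimates only reach a time of order $\varepsilon$. Moreover the waves on a hollow vortex carry energies of both signs, so that the conservation of energy gives no control.

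In a first step we recast the problem as an evolution equation for the conformal map and the velocity of each cavity, in which the other cavities only appear through a holomorphic external field. In a second step we subtract from the unknown its slow response to this field and obtain a normal form. Neither the interactions of three waves nor their interactions with the ambient strain are resonant. The gyrations of two different cavities may be resonant, but their coupling has a symmetric structure which can be absorbed in the energy. The first harmful resonance involves the next multipole of the external field, and it is responsible for the time scale $\varepsilon^{-1}$.

## 2 Main results

### 2.1 Dynamics of cavities with fixed size

We identify $\mathbb R^2$ with $\mathbb C$ and fix $N\ge1$, $\kappa_j\in\mathbb R\setminus\{0\}$ and $r_j>0$. The fluid occupies the complement of $N$ disjoint closed Jordan domains $B_j(t)$, and

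$$
\begin{gathered}
\partial_tu+(u\cdot\nabla)u+\nabla P=0,\quad \operatorname{div}u=\operatorname{curl}u=0,\quad u\to0\ \text{at infinity},\\
\partial B_j(t)\ \text{moves with the fluid},\qquad P=P_j(t)\ \text{on }\partial B_j(t),\\
\oint_{\partial B_j}\bar u\,dz=2\pi\kappa_j,\qquad |B_j|=\pi\varepsilon^2r_j^2 .
\end{gathered}\tag{2.1}
$$

The pressures $P_j(t)$ are the multipliers associated with the area constraints. The point vortex system is

$$
z_j'=K_j(z),\qquad \overline{K_j(z)}:=\sum_{k\ne j}\frac{\kappa_k}{i(z_j-z_k)}. \tag{2.2}
$$

*Conformal unknowns.* On $\mathbb T=\mathbb R/2\pi\mathbb Z$ we write $e_m(\alpha)=e^{-im\alpha}$, $f=\sum\hat f(m)e_m$ and $D=i\partial_\alpha$, so that $De_m=me_m$. Let $\mathbb P_\pm$ be the projections on the modes $\pm m\ge1$, and

$$
\mathcal X^n:=\{(y,x)\in H^n\times H^{n+1/2}:\ \hat y(m)=0\text{ for }m\le1,\ \hat x(m)=0\text{ for }m\le0\}.
$$

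With a small $U=(y,x)\in\mathcal X^2$ we associate the functions $Z$ and $V$ given by

$$
Z'=i\rho\,e_{-1}e^y,\quad \hat Z(0)=0,\quad V=-i\rho^{-1}e_1e^x,\quad \rho^{-2}:=1-\sum_{m\ge2}\frac{|\widehat{e^y}(m)|^2}{m-1},\quad\rho>0.
$$

Then $Z(\mathbb T)$ is a Jordan curve enclosing the area $\pi$, and $Z$ is the trace of the Riemann map of its exterior. Moreover $V=\mathcal V\circ Z$, where $\mathcal V$ is holomorphic outside the curve and $\mathcal V(\zeta)=(i\zeta)^{-1}+O(\zeta^{-2})$. A *state* $(h,U)=(h_j,U_j)_{1\le j\le N}$, with $h_j\in\mathbb C$, describes the configuration

$$
\partial B_j=h_j+\varepsilon r_jZ_j(\mathbb T),\qquad \bar u(z)=\sum_j\frac{\kappa_j}{\varepsilon r_j}\,\mathcal V_j\Big(\frac{z-h_j}{\varepsilon r_j}\Big).
$$

By the Riemann mapping theorem and Cauchy's formula, every configuration close to a family of circular hollow vortices has this form.

Throughout, $s$ is a fixed integer larger than an absolute constant $s_0$, and $d>0$ is fixed. Constants may depend on $s$, $d$, $N$, the $\kappa_j$ and the $r_j$. We write $h_{jk}=h_j-h_k$, we call a state *separated* if $|h_{jk}|>d$ for $j\neq k$, and we define its amplitude by

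$$
\delta:=\Big(\sum_j\|U_j\|_{\mathcal X^s}^2+\varepsilon^4\Big)^{1/2}.
$$

**Theorem 2.1.** *There is $\delta_*>0$ with the following property. Among separated states with $\delta<\delta_*$, every initial state gives rise to a unique maximal solution of (2.1) such that, on its interval of existence $[0,T_\varepsilon)$, $h$ is $C^1$ and $U_j\in C(\mathcal X^s)\cap C^1(\mathcal X^{s-1})$. If $T_\varepsilon<\infty$, then $\limsup\delta=\delta_*$ or $\liminf\min_{j\ne k}|h_{jk}|=d$ as $t\to T_\varepsilon$.*

### 2.2 Lifespan of shrinking cavities

We define the centres of vorticity by $z_j:=(2\pi\kappa_j)^{-1}\oint_{\partial B_j}z\operatorname{Re}(\bar u\,dz)$.

**Theorem 2.2.** *There are $c,C>0$ such that the following holds if $\delta_0:=\delta(0)\le c$. Let*

$$
T^*:=\frac c\varepsilon\log\Big(1+\frac{\varepsilon^3}{\delta_0^2}\Big).
$$

*(i) For $t<\min(T_\varepsilon,T^*)$ one has $\delta(t)\le C\min(\delta_0e^{C\varepsilon t},\ \delta_0+\varepsilon^{3/2})$. Moreover $T_\varepsilon\ge T^*$ unless two centres $h_j$ reach the distance $d$ earlier.*

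*(ii) On the same interval, $|z_j-h_j|+|z_j'-K_j(z)|\le C\varepsilon(\varepsilon+\delta)$.*

*(iii) Suppose that $N\le2$ or that all the $\kappa_j$ have the same sign, and fix $h(0)$. If $d$ and then $\delta_0$ are chosen small enough, then $T_\varepsilon\geq T^*$.*

For well-prepared data, meaning $\delta_0=O(\varepsilon^2)$, the time $T^*$ is of order $\varepsilon^{-1}|\log\varepsilon|$.

### 2.3 Convergence to the point vortex system

The coefficient $\xi_j:=\hat x_j(1)$ measures $\varepsilon$ times the velocity of the cavity relative to the ambient flow. If this velocity is of order one, then $T^*$ is only of order one. The next result removes this limitation.

**Theorem 2.3.** *Let $z^0$ be a solution of (2.2) on $[0,T]$ whose mutual distances stay larger than $2d$. Consider initial states such that, as $\varepsilon\to0$,*

$$
h(0)=z^0(0),\qquad \xi_j(0)=O(\varepsilon),\qquad \|U_j(0)-(0,\xi_j(0)e_1)\|_{\mathcal X^s}=o(\varepsilon). \tag{2.3}
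$$

*Then $T_\varepsilon>T$ for small $\varepsilon$, and uniformly on $[0,T]$,*

$$
\|U_j\|_{\mathcal X^s}=O(\varepsilon),\qquad |h_j-z_j^0|=O(\varepsilon^2).
$$

*Condition (2.3) holds in particular when the cavities are initially discs centred at the points $z_j^0(0)$, moving with arbitrary velocities independent of $\varepsilon$.*

### 2.4 Instability of a translating pair

The exponential factor in Theorem 2.2 cannot be removed.

**Theorem 2.4.** *Let $N=2$, $\kappa_2=-\kappa_1$ and $r_2^2/r_1^2\notin\{1,1\pm2^{-1/2}\}$. Fix $h(0)$ with $L:=|h_{12}(0)|>2d$, and let $\lambda:=2\sqrt2\,|\kappa_1|r_1L^{-3}$. There are $M,c_1>0$ such that, for small $\varepsilon$, the solution with $U_1(0)=(0,M\varepsilon^2e_1)$ and $U_2(0)=0$ exists for $t\le c_1\varepsilon^{-1}|\log\varepsilon|$ and satisfies there*

$$
\|U_1(t)\|_{\mathcal X^s}\ge\varepsilon^2e^{\lambda\varepsilon t}.
$$

## 3 Comments and organization of the paper

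### 3.1 Comments

When $N=1$, the parameter $\varepsilon$ is only a choice of units. Letting it tend to $0$ in Theorem 2.2 shows that a perturbation of size $\delta_0$ of the circular hollow vortex exists during $c\,\delta_0^{-2}$ rotation periods. Such cubic lifespans are known for gravity waves [21, 10] and for self-gravitating drops [2]. See [15] for longer times in the case of circular vortex sheets with surface tension.

For cores made of rotational fluid, Meyer [14] obtains confinement during a time $\varepsilon^{-1}|\log\varepsilon|^{-1/2}$, also under a separation condition.

Theorem 2.4 gives a growth by a negative power of $\varepsilon$. It does not say that the solution breaks down. We do not treat surface tension, solid walls or cores of variable area, and we do not optimize $s_0$.

Several tools come from earlier work. Conformal variables are classical for water waves [7, 10]. They were used for one hollow vortex by Ruban and Rasmussen [17], where the frequencies $m\pm\sqrt m$ appear. Correcting the energy by cubic terms is the modified energy method of [11, 10]. Subtracting a slowly varying drift and its corrector before estimating the energy is the modulation technique used for a rigid body in [8]. The resonance behind Theorem 2.4 was found by Llewellyn Smith and Crowdy [12] in a numerical study of the linear stability of one hollow vortex in a prescribed strain.

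### 3.2 Organization of the paper

Section 4 deals with one cavity in a given field, and Section 5 expands the field created by the other cavities. Theorems 2.2 and 2.3 are proved in Sections 6 and 7. They rely on a normal form, Proposition 6.1. Theorem 2.4 is proved in Section 8. The normal form and Theorem 2.1 are established in Section 9, which only uses Sections 4 and 5.

## 4 Case of one cavity in a given field

### 4.1 Recasting of the system

We drop the index $j$. Let $\mathcal O$ be the Banach space of the series $\sum g_n\zeta^n$ with $\sum3^n|g_n|<\infty$. Near the cavity we write

$$
\bar u(h+\varepsilon r\zeta)=\frac{\kappa}{\varepsilon r}\big(\mathcal V(\zeta)+\mathcal F(\zeta)\big),\qquad \mathcal F\in\mathcal O .
$$

We set $\tau=t/\varepsilon^2$ and $\omega=\kappa/r^2$. A dot denotes $\omega^{-1}\partial_\tau$, with the value of $\omega$ of the cavity under consideration. Let

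$$
\mathcal G:=\mathcal F-\mathcal F(0),\qquad \mathcal H:=\dot{\mathcal F}.
$$

Every function $f$ on $\mathbb T$ splits in a unique way as $\mathcal Rf+\mathcal Cf$, where $\mathcal Rf$ is real and $\mathcal Cf$ has no negative mode and a purely imaginary mean. Explicitly,

$$
\mathcal Rf=2\operatorname{Re}\mathbb P_-f+\operatorname{Re}\hat f(0),\qquad \mathcal Cf=\mathbb P_+(f-\bar f)+i\operatorname{Im}\hat f(0).
$$

We define successively

$$
\begin{gathered}
W=V+\mathcal G(Z),\quad q=\bar W/Z',\quad b=\mathcal Rq,\quad \ell=\widehat{Z'\mathcal Cq}(0)=i\rho\,\widehat{\mathcal Cq}(1),\\
\Sigma=\mathcal H(Z)+\mathcal G'(Z)(\bar W-\ell),\\
\varphi=iZ'(bV'+\Sigma)=be^{x+y}(1+Dx)+iZ'\Sigma,\qquad A=\mathcal R\varphi,
\end{gathered}\tag{4.1}
$$

and

$$
\mathcal N(U,\mathcal G,\mathcal H):=\Big(i\,\mathbb P_+\big[\mathcal Cq-D\mathcal Cq-(Dy)\,\mathcal Cq\big],\ \ i\,\mathbb P_+\big[e^{-x-y}\mathcal C\varphi\big]\Big). \tag{4.2}
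$$

The first component has no mode $1$. For $n\ge2$, the map $\mathcal N$ is real analytic near $0$ from $\mathcal X^n\times\mathcal O^2$ to $H^{n-1}\times H^{n-1}$. It is affine in $\mathcal H$.

**Lemma 4.1.** *The two boundary conditions in (2.1) hold on the cavity if and only if*

$$
\dot h=\varepsilon r\big(\overline{\mathcal F(0)}+\ell\big),\qquad \dot U=\mathcal N(U,\mathcal G,\mathcal H). \tag{4.3}
$$

*Proof.* Since the circulations are constant, the acceleration of the fluid is a gradient. The condition on the pressure thus means that this acceleration is normal to the boundary.

Let $\tilde\ell=\dot h/(\varepsilon r)-\overline{\mathcal F(0)}$. The kinematic condition means that $\tilde\ell+\dot Z+\tilde bZ'=\bar W$ for some real function $\tilde b$. Now $(\tilde\ell+\dot Z)/Z'$ has no negative mode, and its mean is $-i\dot\rho/\rho$. Hence this condition reads

$$
\tilde b=b,\qquad\tilde\ell=\ell,\qquad\ell+\dot Z=Z'\mathcal Cq.
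$$

The conjugate of the rescaled acceleration is then $\dot V+bV'+\Sigma$. It is normal if and only if $iZ'\dot V+\varphi$ is real. Since $-iZ'\dot V$ has no negative mode and has mean $i\dot\rho/\rho$, this means $Z'\dot V=i\,\mathcal C\varphi$. Computing $\dot Z'/Z'$ and $\dot V/V$ and applying $\mathbb P_+$ gives (4.3).

Conversely, (4.3) gives back these identities up to the zero modes of $\dot Z'/Z'$ and $\dot V/V$, which are real on both sides. Thus

$$
\ell+\dot Z+bZ'=\bar W+c_1Z,\qquad Z'(\dot V+bV'+\Sigma)=-iA+c_2e^{x+y},
$$

with $c_1,c_2\in\mathbb R$. The derivative of the enclosed area is $\operatorname{Im}\oint W\,dZ+2\pi c_1=2\pi c_1$, so $c_1=0$. The derivative of $\oint(V+\mathcal F(Z))\,dZ=2\pi$ is then $\int(-iA+c_2e^{x+y})\,d\alpha+\oint W\,d\bar W$. Its real part is $2\pi c_2$, so $c_2=0$. ∎

### 4.2 Linearization and resonances

Write $\mathcal G=\sum_{n\ge1}g_n\zeta^n$, $\mathcal H=\sum_{n\ge0}\mathsf h_n\zeta^n$ and $G_m:=-i\bar g_{m-1}$, with $G_1=0$. At the origin $q=b=\varphi=A=1$. At first order,

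$$
\mathcal Cq=-x-y+\sum G_me_m,\qquad \mathcal C\varphi=x+y+Dx+\sum\big((m-1)G_m+\bar{\mathsf h}_{m-1}\big)e_m .
$$

Therefore $\ell=-i\hat x(1)$ at first order, and the linearized system is

$$
\begin{aligned}
\dot{\hat y}(m)&=i(m-1)\big(\hat y(m)+\hat x(m)-G_m\big),\\
\dot{\hat x}(m)&=i\big(\hat y(m)+(m+1)\hat x(m)+(m-1)G_m+\bar{\mathsf h}_{m-1}\big).
\end{aligned}\tag{4.4}
$$

Without forcing, $\hat y(m)+(1\pm\sqrt m)\hat x(m)$ oscillates with the frequency $m\pm\sqrt m$. For $m=1$ and the sign $-$ this quantity vanishes identically, because the translations are carried by $h$.

Accordingly, let $\mathcal Y^n$ be the space of the pairs $v=(v^+,v^-)\in H^n\times H^n$ such that $v^+$ has only modes $m\ge1$ and $v^-$ only modes $m\ge2$. Let $\Pi$ be the projection on this space, and let $\Pi'$ be the projection of both components on the modes $m\ge2$. We set $\mathbf e=(e_1,0)$, $\varsigma=\operatorname{diag}(1,-1)$ and

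$$
\Lambda:=D+\varsigma D^{1/2},\qquad \mathcal LU:=D^s\big(y+x+D^{1/2}x,\ y+x-D^{1/2}x\big).
$$

Then $\Lambda$ is invertible, and $\mathcal L$ is an isomorphism from $\mathcal X^{s+n}$ to $\mathcal Y^n$ which turns the unforced system (4.4) into $\dot v=i\Lambda v$.

We will treat the strain $S=g_1$ as one more oscillator. With a pair $p=(v,S)$ we associate *amplitudes* $p_\nu$, wave numbers $m_\nu$ and frequencies $\lambda_\nu$ as follows:

- $p_\nu=\hat v^\pm(m)$, with $m_\nu=m$ and $\lambda_\nu=m\pm\sqrt m$, for each mode allowed in $\mathcal Y^n$;
- $p_\nu=\bar S$, with $m_\nu=2$ and $\lambda_\nu=0$;
- the conjugates of these, with opposite wave numbers and frequencies.

A rotation of the plane by an angle $\theta$ replaces $U$ by $U(\cdot-\theta)$ and $\mathcal G(\zeta)$ by $e^{-i\theta}\mathcal G(e^{-i\theta}\zeta)$, and likewise for $\mathcal H$. It multiplies $p_\nu$ by $e^{im_\nu\theta}$. The map $\mathcal N$ is equivariant under this action, and an equivariant multilinear map only contains monomials which conserve the wave number.

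**Lemma 4.2.** *If $m_{\nu_1}+m_{\nu_2}+m_{\nu_3}=0$, then $|\lambda_{\nu_1}+\lambda_{\nu_2}+\lambda_{\nu_3}|\ge1/2$.*

*Proof.* Without strain index, the sum is $\pm\sqrt m\pm\sqrt n\pm\sqrt{m+n}$ with $m,n\ge1$. Its modulus is at least $2-\sqrt2$. With one strain index it is either $\pm4$ or $\pm2\pm\sqrt n\pm\sqrt{n+2}$, whose modulus is at least $\sqrt3-1$. With two strain indices its modulus is $2$ or $6$. Three strain indices cannot occur. ∎

## 5 Asymptotic expansion of the external fields

Let $M_{k,n}$ be the mean of $e^{x_k+y_k}Z_k^n$. Then $M_{k,0}=1$, $M_{k,1}=\rho_k\xi_k$, and $M_{k,n}$ vanishes at $U_k=0$ for $n\ge1$. Cauchy's formula for $\mathcal V_k$ gives

$$
\mathcal F_j(\zeta)=\frac{\varepsilon r_j}{i\kappa_j}\sum_{k\ne j}\kappa_k\sum_{n\ge0}\frac{(\varepsilon r_k)^nM_{k,n}}{(h_{jk}+\varepsilon r_j\zeta)^{n+1}} . \tag{5.1}
$$

Let $\mathcal F_j^0$ be the contribution of $n=0$, and set

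$$
\mathcal G_j^0=\mathcal F_j^0-\mathcal F^0_j(0),\qquad
\mathcal H_j^0=\frac{\varepsilon^2}{\omega_j}\,\partial_h\mathcal F_j^0\cdot K(h),\qquad
S_j=\frac{i\varepsilon^2r_j^2}{\kappa_j}\sum_{k\ne j}\frac{\kappa_k}{h_{jk}^2}.
$$

Then $\mathcal G_j^0=S_j\zeta+O(\varepsilon^3)$ and $\mathcal H_j^0=O(\varepsilon^3)$, and these relations can be differentiated in $h$. From now on we write

$$
\mathfrak e:=\varepsilon^2\delta^2+\varepsilon^3\delta ,
$$

and we constantly use that $\varepsilon^2\le\delta$.

**Lemma 5.1.** *For separated states of small amplitude, the $\mathcal H_j$ are determined by (4.3) as analytic functions of $\varepsilon$, of the $h_{kl}^{-1}$ and of $U\in(\mathcal X^2)^N$. Along solutions,*

$$
\partial_\tau h_j=\varepsilon^2K_j(h)-i\varepsilon\omega_jr_j\xi_j+O(\varepsilon\delta^2), \tag{5.2}
$$

$$
\mathcal G_j=\mathcal G_j^0+O(\varepsilon^3\delta),\qquad \dot{\mathcal H}_j=O(\varepsilon^2\delta), \tag{5.3}
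$$

$$
\mathcal H_j=\mathcal H_j^0-iS_j\xi_j+\frac{\varepsilon^2}{\omega_j\kappa_j}\sum_{k\ne j}\frac{r_jr_k\omega_k\kappa_k}{h_{jk}^2}\,\xi_k+O(\mathfrak e). \tag{5.4}
$$

*Proof.* By (5.1), $\mathcal F_j$ is analytic in $U\in(H^1\times H^1)^N$, with $\partial_h\mathcal F_j=O(\varepsilon)$ and $\partial_U\mathcal F_j=O(\varepsilon^2)$. The chain rule gives

$$
\omega_j\mathcal H_j=\partial_h\mathcal F_j\cdot\partial_\tau h+\sum_k\omega_k\,\partial_{U_k}\mathcal F_j\cdot\mathcal N(U_k,\mathcal G_k,\mathcal H_k),
$$

where $\partial_\tau h$ is given by (4.3). This is an affine system for the $\mathcal H_j$, which is solved by a Neumann series. Its solution is $\varepsilon^2$ times an analytic function, whence the bound on $\dot{\mathcal H}_j$.

The expansion of $\mathcal G_j$ is read off (5.1). Formula (5.2) follows from (4.3), (5.1) and $\ell_j=-i\xi_j+O(\delta^2)$. We deduce that $\mathcal H_j=O(\varepsilon^3+\varepsilon^2\delta)$, and then from (4.4) that $\dot\xi_k=2i\xi_k+O(\delta^2+\varepsilon^3)$.

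We now differentiate (5.1). Up to $O(\mathfrak e)$, the term $n=0$ contributes

$$
\omega_j\mathcal H_j^0+\frac{\varepsilon^2r_j}{\kappa_j}\sum_{k\neq j}\frac{\kappa_k}{h_{jk}^2}\,(\omega_jr_j\xi_j-\omega_kr_k\xi_k),
$$

the term $n=1$ contributes $2\varepsilon^2r_j\kappa_j^{-1}\sum_{k\ne j}\kappa_kh_{jk}^{-2}\omega_kr_k\xi_k$, and the other terms contribute nothing. This gives (5.4). ∎

Thus (2.1) is equivalent to the closed system formed by the $N$ equations (4.3).

## 6 Lifespan: Proof of Theorem 2.2

### 6.1 Normal form

Let $\mathcal W$ be the space of the quadruples $\mathbf c=(c_1,c_{1/2},c_0,c_{-1/2})$ of functions in $H^6(\mathbb T)$, where $c_1,c_{1/2}$ are real scalars and $c_0,c_{-1/2}$ are complex $2\times2$ matrices. We set

$$
\operatorname{Op}(\mathbf c):=ic_1D+ic_{1/2}\,\varsigma D^{1/2}+c_0+c_{-1/2}D^{-1/2}.
$$

Linear and multilinear maps are understood over $\mathbb R$, and $\|\cdot\|$ is the norm of $\mathcal Y^0$ or of $\mathcal Y^0\times\mathbb C$.

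**Proposition 6.1.** *There exist equivariant maps, independent of $\varepsilon$ and $j$,*

- *$\mathbf c^{(1)}:\mathcal Y^{-1}\times\mathbb C\to\mathcal W$ bounded linear, and $Q:(\mathcal Y^{-1}\times\mathbb C)^2\to\mathcal Y^0$ bounded bilinear,*
- *$\mathbf c^{(2)}:\mathcal Y^{-1}\to\mathcal W$ and $R_3:\mathcal Y^{-1}\to\mathcal Y^0$, analytic near $0$ and vanishing there to the orders $2$ and $3$ respectively,*

*with the following property. Each solution has modulated unknowns $v_j\in C(\mathcal Y^0)$, with $\|v_j-\mathcal LU_j\|\lesssim\varepsilon^2+\delta^2$, such that*

$$
\dot v_j=i\Lambda v_j+\Pi\operatorname{Op}(\mathbf c_j)v_j+Q(p_j,p_j)+R_3(v_j)+J_j\,\mathbf e+O(\mathfrak e) \tag{6.1}
$$

*with an error in $\mathcal Y^0$. Here $p_j=(v_j,S_j)$, $a_j=\hat v_j^+(1)$, and*

$$
\mathbf c_j=\mathbf c^{(1)}(p_j)+\mathbf c^{(2)}(v_j)+O(\varepsilon^3+\varepsilon^2\delta),\qquad
J_j=\frac{i\varepsilon^2}{\omega_j\kappa_j}\sum_{k\ne j}\frac{r_jr_k\omega_k\kappa_k}{\bar h_{jk}^2}\,\bar a_k .
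$$

*Moreover, let $\mathfrak X(v)$ be the right hand side of (6.1) with $S_j$, $J_j$ and both error terms set to zero. Then its Taylor coefficients with respect to the amplitudes are purely imaginary.*

The proof is given in Section 9. For a curve $p=(v,S)$ we introduce the defect

$$
\operatorname{def}(p):=\|\dot v-i\Lambda v\|_{\mathcal Y^{-1}}+|\dot S|.
$$

By (5.2) and (6.1),

$$
|\dot S_j|\lesssim\varepsilon^4+\varepsilon^3\delta,\qquad \operatorname{def}(p_j)\lesssim\delta^2. \tag{6.2}
$$

### 6.2 Modulated energy estimates

The next lemma has two size parameters because it will be used twice.

**Lemma 6.2.** *Let $\tilde\Pi$ be $\Pi$ or $\Pi'$, and let $\tilde Q:(\mathcal Y^{-1}\times\mathbb C)^2\to\mathcal Y^0$ be bounded, bilinear and equivariant. There is a bounded trilinear form $\mathcal T$ on $\mathcal Y^0\times\mathbb C$ with the following property. Let $p$ and $p'=(w,S)$ be curves, with $w=\tilde\Pi w\in C(\mathcal Y^0)$ and*

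$$
\dot w=i\Lambda w+\tilde\Pi\big(\operatorname{Op}(\mathbf c)w+\tilde Q(p,p')\big)+R .
$$

*Assume that, for some functions $\eta\lesssim\delta\le1$ and $\delta^2\le\vartheta\lesssim\delta$,*

$$
\|p\|\lesssim\delta,\quad \operatorname{def}(p)\lesssim\delta^2,\quad \|p'\|\lesssim\eta,\quad |\dot S|+\|R\|\lesssim\delta\eta,\quad \|\mathbf c-\mathbf c^{(1)}(p)\|_{\mathcal W}\lesssim\vartheta .
$$

*Then*

$$
\big(\|w\|^2+\mathcal T(p,p',p')\big)^{\textstyle\cdot}=2\operatorname{Re}\langle R,w\rangle+O(\vartheta\eta^2).
$$

*Proof.* The hypotheses imply $\operatorname{def}(p')\lesssim\delta\eta$. The derivative of $\|w\|^2$ is $2\operatorname{Re}\langle R,w\rangle$ plus two terms, which we treat in turn.

*The bilinear term.* We have

$$
2\operatorname{Re}\langle\tilde Q(p,p'),w\rangle=\sum t_{\nu_1\nu_2\nu_3}\,p_{\nu_1}p'_{\nu_2}p'_{\nu_3},
$$

where the wave numbers $m_1,m_2,m_3$ have zero sum. Testing $\tilde Q$ on single modes gives $|t|\lesssim|m_1m_2|^{-1}$. We put in $\mathcal T$ the same sum with the coefficients $-t/(i\Delta)$, where $\Delta=\lambda_{\nu_1}+\lambda_{\nu_2}+\lambda_{\nu_3}$. This is allowed by Lemma 4.2. Its derivative cancels the term above, up to sums in which one factor is replaced by its defect. Since

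$$
\frac{\max|m_i|}{|m_1m_2|}\le\frac1{|m_1|}+\frac1{|m_2|},
$$

the inequalities of Young and Cauchy–Schwarz bound these sums by $\operatorname{def}(p)\eta^2+\delta\eta\operatorname{def}(p')\lesssim\delta^2\eta^2$.

*The quasilinear term.* Because $c_1$ and $c_{1/2}$ are real,

$$
2\operatorname{Re}\langle\operatorname{Op}(\mathbf c)w,w\rangle=\operatorname{Re}\sum_{\sigma,\sigma',m,n}t^{\sigma\sigma'}(m,n)\,\hat w^\sigma(n)\,\overline{\hat w^{\sigma'}(n+m)},
$$

where

$$
t^{\sigma\sigma'}=\mathbf 1_{\sigma=\sigma'}\big[-im\,\hat c_1(m)+i\sigma(\sqrt n-\sqrt{n+m})\,\hat c_{1/2}(m)\big]+2\hat c_0^{\sigma'\sigma}(m)+2n^{-1/2}\hat c_{-1/2}^{\sigma'\sigma}(m).
$$

This form is $O(\|\mathbf c\|_{\mathcal W}\eta^2)$, so we may replace $\mathbf c$ by $\mathbf c^{(1)}(p)$ in it. By equivariance and boundedness, the $m$-th Fourier coefficient of $\mathbf c^{(1)}(p)$ is a combination of the $p_\nu$ with $m_\nu=m$, with coefficients $O(|m|^{-7})$. We are thus left with the real part of a sum, over $\nu$, $\sigma$ and $\sigma'$, of terms

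$$
p_\nu\sum_nt_\nu(n)\,\hat w^\sigma(n)\,\overline{\hat w^{\sigma'}(n+m)},\qquad m=m_\nu .
$$

We extend $t_\nu$ by zero when one of the two modes is not in the range of $\tilde\Pi$, and we set

$$
[t]:=\sup_n\big(|t(n)|+|n||t(n+1)-t(n)|\big).
$$

Then $|t_\nu|\lesssim|m|^{-6}$ and $[t_\nu]\lesssim|m|^{-5}$. The divisor is now

$$
\Delta(n)=\lambda_\nu-m+\sigma\sqrt n-\sigma'\sqrt{n+m},\qquad |\lambda_\nu-m|\le2\sqrt{|m|},
$$

and $|\Delta|\ge1/2$ by Lemma 4.2. Let $n\ge100|m|$. If $\sigma=\sigma'$, then $|\Delta(n+1)-\Delta(n)|\lesssim|m|n^{-3/2}$. If $\sigma\ne\sigma'$, then $|\Delta(n)|\ge\sqrt n$ and $|\Delta(n+1)-\Delta(n)|\lesssim n^{-1/2}$. Consequently $k:=-t_\nu/(i\Delta)$ satisfies

$$
[k]\lesssim|m|^{-4},\qquad\text{and}\qquad |k(n)|\lesssim|m|^{-4}n^{-1/2}\ \text{ if }\sigma\ne\sigma'. \tag{6.3}
$$

We add to $\mathcal T$ the real part of the sum of these terms with $t_\nu$ replaced by $k$. Differentiating it along the linear flow cancels the quasilinear term. The defect of $p$ contributes $O(\delta^2\eta^2)$. So do the terms of order at most zero in the equation for $w$, which are $O(\delta\eta)$ in $\mathcal Y^0$.

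There remain the contributions of $c_1$ and $c_{1/2}$. They are $ip_\nu$ times

$$
\sum_{n,l}\hat c_1(l)\big[k(n+l)\,n-k(n)(n+l+m)\big]\hat w^\sigma(n)\overline{\hat w^{\sigma'}(n+l+m)}
$$

and

$$
\sum_{n,l}\hat c_{1/2}(l)\big[\sigma k(n+l)\sqrt n-\sigma'k(n)\sqrt{n+l+m}\big]\hat w^\sigma(n)\overline{\hat w^{\sigma'}(n+l+m)} .
$$

We have $n|k(n+l)-k(n)|\lesssim|l|[k]$. Hence the first bracket, and the second one if $\sigma=\sigma'$, are $O((|l|+|m|)|m|^{-4})$. If $\sigma\ne\sigma'$, the same bound holds for each half of the second bracket by (6.3). Summing over $l$, $n$ and $\nu$ gives $O(\delta^2\eta^2)$.

These computations are legitimate when $w\in C(\mathcal Y^1)$. The general case follows by smoothing the data and the source in the linear equation satisfied by $w$, see Section 9.2. ∎

We now turn to the terms $J_j$. They are resonant when $\omega_j=-\omega_k$, but no division by $\omega_j+\omega_k$ is needed. Let

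$$
I:=\frac{\varepsilon^2}2\operatorname{Re}\sum_{j\ne k}\frac{\kappa_j\kappa_kr_jr_k}{h_{jk}^2}\,a_ja_k .
$$

**Lemma 6.3.** *One has $\partial_\tau I+\sum_j2\kappa_j^2\omega_j\operatorname{Re}(J_j\bar a_j)=O(\varepsilon^2\delta^3)$.*

*Proof.* Conjugating and symmetrizing in $(j,k)$, we find that the sum equals

$$
-\varepsilon^2\operatorname{Re}\sum_{j\ne k}i(\omega_j+\omega_k)\frac{\kappa_j\kappa_kr_jr_k}{h_{jk}^2}\,a_ja_k .
$$

On the other hand $\partial_\tau a_j=2i\omega_ja_j+O(\delta^2)$ by (6.2), and $\partial_\tau h=O(\delta)$ by (5.2). ∎

### 6.3 Conclusion

*Proof of (i).* We apply Lemma 6.2 to (6.1) with $\tilde\Pi=\Pi$, $p=p'=p_j$, $\eta=\delta$ and $\vartheta=\delta^2+\varepsilon^3$. Let

$$
E:=\sum_j\kappa_j^2\big(\|v_j\|^2+\mathcal T(p_j,p_j,p_j)\big)+I+\varepsilon^4 .
$$

For $\delta_*$ small, $E$ is comparable to $\delta^2$. By Lemmas 6.2 and 6.3, $|\partial_\tau E|\lesssim(\delta^2+\varepsilon^3)\delta^2$. In the original time this reads

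$$
E'\le C_1(\varepsilon+\varepsilon^{-2}E)E .
$$

Hence $e^{C_1\varepsilon t}/E(t)\ge1/E(0)-\varepsilon^{-3}(e^{C_1\varepsilon t}-1)$. As long as $e^{C_1\varepsilon t}\le1+\varepsilon^3/(2E(0))$, we obtain

$$
E(t)\le2E(0)e^{C_1\varepsilon t}\le2E(0)+\varepsilon^3 .
$$

For $c$ small this range contains $[0,T^*]$, and $\delta\le\delta_*/2$ on it. We conclude with Theorem 2.1.

*Proof of (ii).* The difference $z_j-h_j$ is $\varepsilon r_j$ times the mean of $Z_j\operatorname{Re}\big((V_j+\mathcal F_j(Z_j))Z_j'\big)$. This mean is $O(\varepsilon+\delta)$.

Since the pressure is constant on $\partial B_j$, the material derivative of $\operatorname{Re}(\bar u\,dz)$ along this curve is $d(|u|^2/2)$. An integration by parts gives Blasius' formula

$$
2\pi\kappa_j\bar z_j'=\frac12\oint_{\partial B_j}\bar u^2dz=\frac{\kappa_j^2}{\varepsilon r_j}\oint\mathcal V_j\mathcal F_j\,d\zeta=\frac{2\pi\kappa_j^2}{\varepsilon r_j}\big(\mathcal F_j(0)+O(\varepsilon^2\delta)\big).
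$$

By (5.1), $z_j'=K_j(h)+O(\varepsilon\delta)$, and (ii) follows.

*Proof of (iii).* In both cases the function

$$
\Psi(z)=\sum_{j<k}|\kappa_j\kappa_k|\big(|z_j-z_k|^2-\log|z_j-z_k|\big)
$$

is conserved by (2.2). On the set $\{\Psi\le\Psi(h(0))+1\}$ the mutual distances are bounded, and they are larger than $2d$ if $d$ is small. While $z$ stays in this set, (i) and (ii) show that $\Psi(z)$ varies before the time $T^*$ by at most

$$
C(\varepsilon+\delta_0)\log(1+\varepsilon^3/\delta_0^2)\lesssim\varepsilon|\log\varepsilon| .
$$

Here we used $\log(1+X^2)\le X$ and $\delta_0\ge\varepsilon^2$. Thus $z$ does not leave the set, and the state remains separated. ∎

## 7 Convergence to the point vortex system: Proof of Theorem 2.3

The idea is to separate the gyration of each cavity, together with the harmonics that it generates, from the other waves.

### 7.1 Gyrating cavities

There are constant vectors $\chi_2,\chi_3\in\mathbb R^2$ and $\gamma\in\mathbb R$ such that $\Phi(a):=a\mathbf e+a^2\chi_2e_2+a^3\chi_3e_3$ satisfies

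$$
\mathfrak X(\Phi(a))=\Phi'(a)\,i(2+\gamma|a|^2)a+O(|a|^4). \tag{7.1}
$$

Indeed, by equivariance the only quadratic monomial in $\mathfrak X(\Phi(a))$ is $a^2$, on the mode $2$. The cubic ones are $a^3$ on the mode $3$ and $|a|^2a$ on $\mathbf e$. The first two determine $\chi_2$ and $\chi_3$, since $4\ne2\pm\sqrt2$ and $6\ne3\pm\sqrt3$. The last one determines $\gamma$. All these numbers are real by the last assertion of Proposition 6.1.

### 7.2 Modulated energy estimates

We work on a subinterval $[0,T']$ of $[0,T]$ on which the solution exists and $\delta\le M\varepsilon$, where $M$ will be chosen later. Until then, constants may depend on $M$. We write

$$
v_j=\Phi(a_j)+w_j,\qquad p_j'=(w_j,S_j),\qquad \eta=\Big(\sum_j\|w_j\|^2+\varepsilon^4\Big)^{1/2}.
$$

Then $w_j=\Pi'w_j$ and $\varepsilon^2\le\eta\lesssim\varepsilon$. By (2.3), $\eta(0)=o(\varepsilon)$.

We drop the index $j$ and compare the right hand side of (6.1) with $\mathfrak X(\Phi(a))$. We have $\mathfrak e=O(\varepsilon^4)$, $R_3(v)-R_3(\Phi(a))=O(\varepsilon^2\eta)$ and

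$$
\mathbf c=\mathbf c^{(1)}(\Phi(a),0)+\mathbf c^{(2)}(\Phi(a))+\mathbf c^{(1)}(p')+O(\varepsilon\eta).
$$

Therefore

$$
\dot v=\mathfrak X(\Phi(a))+i\Lambda w+\Pi'\operatorname{Op}(\mathbf c)w+\tilde Q(p,p')+J\mathbf e+O(\varepsilon^2\eta),
$$

where

$$
\tilde Q(p,p')=Q(p,p')+Q(p',(a\mathbf e,0))+\Pi\operatorname{Op}(\mathbf c^{(1)}(p'))(a\mathbf e)+(\Pi-\Pi')\operatorname{Op}(\mathbf c^{(1)}(p))w .
$$

This bilinear map satisfies the assumptions of Lemma 6.2. Let $\tilde Q_1$ be its component on $\mathbf e$. By (7.1),

$$
\dot a=i(2+\gamma|a|^2)a+\tilde Q_1(p,p')+J+O(\varepsilon^2\eta). \tag{7.2}
$$

In particular $\dot a-i(2+\gamma|a|^2)a=O(\varepsilon\eta)$. Since $\Pi'\Phi'(a)=O(\varepsilon)$, we infer that

$$
\dot w=i\Lambda w+\Pi'\big(\operatorname{Op}(\mathbf c)w+\tilde Q(p,p')\big)+O(\varepsilon^2\eta).
$$

We apply Lemma 6.2 with $\tilde\Pi=\Pi'$, with $\varepsilon$ in place of $\delta$, and with $\vartheta=\varepsilon^2$. It provides a quantity comparable to $\eta^2$ whose derivative in $\tau$ is $O(\varepsilon^2\eta^2)$. Since $\tau\le T\varepsilon^{-2}$, Gronwall's lemma gives

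$$
\eta\lesssim\eta(0)=o(\varepsilon)\quad\text{on }[0,T']. \tag{7.3}
$$

Next, since $\gamma$ is real, (7.2) yields

$$
(|a|^2)^{\textstyle\cdot}=2\operatorname{Re}\big(\bar a\,\tilde Q_1(p,p')\big)+2\operatorname{Re}(J\bar a)+O(\varepsilon^3\eta).
$$

The first term is a trilinear form in $(p,p',p)$ of the kind treated in the first part of the proof of Lemma 6.2. As $\operatorname{def}(p)\lesssim\varepsilon^2$ and $\operatorname{def}(p')\lesssim\varepsilon\eta$, it is the derivative of a quantity of size $O(\varepsilon^2\eta)$, up to $O(\varepsilon^3\eta)$. The second term is handled by Lemma 6.3. Integrating and using (7.3), we obtain

$$
\sum_j\kappa_j^2|a_j(t)|^2=\sum_j\kappa_j^2|a_j(0)|^2+o(\varepsilon^2). \tag{7.4}
$$

### 7.3 Passage to the limit

By (7.3) and (7.4), $\delta\le M_0\varepsilon$ on $[0,T']$ for small $\varepsilon$, with $M_0$ independent of $M$. We choose $M=2M_0$.

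The proof of Theorem 2.2 (ii) applies to any separated solution. It gives $z=h+O(\varepsilon^2)$ and $z'=K(z)+O(\varepsilon^2)$. Hence $|h-z^0|=O(\varepsilon^2)$ by Gronwall's lemma, and the mutual distances stay larger than $3d/2$. By continuity and Theorem 2.1, we can take $T'=T$.

It remains to consider discs with velocities $\beta_j$. In this case $y_j=0$ and $Z_j=e_{-1}$, and the kinematic condition reads $Z_j'\mathcal Cq_j=\ell_j$ with $\ell_j=\varepsilon r_j\beta_j/\kappa_j-\overline{\mathcal F_j(0)}$. This is equivalent to

$$
e^{x_j}=1+ie_1\Big(\frac{\varepsilon r_j\beta_j}{\kappa_j}-\overline{\mathcal F_j(e_{-1})}\Big).
$$

Since $\partial_U\mathcal F_j=O(\varepsilon^2)$, this system is solved by contraction. Since $\mathcal F_j(0)=O(\varepsilon)$ and $\mathcal G_j=O(\varepsilon^2)$, its solution satisfies (2.3). ∎

## 8 Instability of a pair: Proof of Theorem 2.4

Here $K_1=K_2$. Hence $\mathcal H_j^0=0$ and $\partial_\tau h_{12}=O(\varepsilon\delta)$. By Theorem 2.2 there is $c_1$, independent of $M$, such that for $t\le c_1\varepsilon^{-1}|\log\varepsilon|$ and $\varepsilon$ small depending on $M$, the solution exists and

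$$
\delta\le\varepsilon^{7/4},\qquad |h_{12}(t)-h_{12}(0)|\lesssim\varepsilon|\log\varepsilon| . \tag{8.1}
$$

All the constants below are independent of $M$.

### 8.1 Reduction to two modes

For each cavity, let $G_m$ be the coefficients associated with $\mathcal G_j^0$. We subtract the corresponding steady solutions of (4.4) by setting

$$
\tilde U_j=U_j-\sum_{m=2,3}G_m\,(2,-1)\,e_m .
$$

By Lemma 5.1, $\tilde U_j$ solves the unforced system (4.4) up to $O(\delta^2)$ in $\mathcal X^{s-2}$. For the first cavity we consider

$$
\xi=\hat x_1(1),\qquad \eta=\tfrac14\big(\hat x_1(4)-\hat y_1(4)\big),\qquad G=G_3=-(\varepsilon r_1/\bar h_{12})^3 .
$$

Both $\xi$ and $\eta$ have the frequency $2$. We expand their equations by Taylor's formula, with an error $O(\varepsilon^5)$. By (8.1), this error absorbs $\delta^3$, $\varepsilon^2\delta^2$ and $\varepsilon^4\delta$.

We call a term *removable* if it has the form $\dot\psi-2i\psi+O(\varepsilon^5)$ with $\psi=O(\varepsilon^3)$. Each monomial below is removable as soon as its frequency differs from $2$: one takes for $\psi$ the monomial divided by $i$ times the difference of the frequencies.

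*Linear forcing.* By (4.4), the mode $4$ is forced only by $g_3$ and $\mathsf h_3$. By (5.1) this forcing is $\varepsilon^4c(h_{12})+O(\varepsilon^5)$, which is removable.

The mode $1$ is forced only by $\overline{\mathcal H_1(0)}$. We differentiate (5.1) at $\zeta=0$, using that $M_{2,2}=\hat x_2(2)-\hat y_2(2)$ at first order. Up to $O(\varepsilon^5)$, we find that $\overline{\mathcal H_1(0)}$ is a combination of $\bar\xi_1$, $\bar\xi_2$ and the conjugates of the modes $2$ of $\tilde U_2$, with coefficients $O(\varepsilon^2)$ depending on $h_{12}$. In the time of the first cavity their frequencies are

$$
-2,\qquad 2r_1^2/r_2^2,\qquad (2\pm\sqrt2)\,r_1^2/r_2^2 .
$$

By assumption none of them equals $2$.

*Quadratic terms.* Those which involve $\mathcal H_1$ or $\mathcal G_1-g_1\zeta-g_2\zeta^2$ are $O(\varepsilon^5)$, and so are the products of $G$ with $G$, $S_1$ or their conjugates. The quadratic form in $(\tilde U_1,S_1)$ is removable by Lemma 4.2. The corresponding series converge because this form is bounded on $\mathcal X^2\times\mathbb C$.

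There remain the products of $G$ or $\bar G$ with an amplitude of $\tilde U_1$. By conservation of the wave number, their frequencies are $-(2\pm\sqrt2)$, $6$ and $2$ in the equation for $\xi$. They are $7\pm\sqrt7$ and $2$ in the equation for $\eta$. Thus only $\bar G\eta$ in the first equation and $G\xi$ in the second one are not removable.

### 8.2 Computation of the resonant terms

We insert in (4.1) the fields $\mathcal G=-i\bar G\zeta^2$, $\mathcal H=0$ and

$$
x=\xi e_1-Ge_3+\eta e_4,\qquad y=2Ge_3-3\eta e_4 .
$$

At first order $Z=e_{-1}(1+\varkappa)$ with $\varkappa=-Ge_3+\eta e_4$. Among the quadratic terms we only keep the multiples of $G\xi e_4$, $\bar G\eta e_1$ and their conjugates. With this convention,

$$
q=e^{\bar x-y}+Ge_3(1+2\bar\varkappa-y),\qquad \varphi=be^{x+y}(1+Dx)-2\bar Ge_{-3}(1+\varkappa+y+\bar x).
$$

At first order $b=1+x+\bar x$ and $e^{x+y}(1+Dx)=1+2x$. The quadratic part of $q$ is $-3\bar G\eta e_1-\bar G\bar\xi e_{-4}$. That of $\varphi$ is, up to a real function, $4\bar G\eta e_1-5G\xi e_4-2\bar G\bar\xi e_{-4}$. Hence

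$$
\begin{aligned}
\mathcal Cq&=-\xi e_1+2\eta e_4-3\bar G\eta e_1+G\xi e_4,\\
\mathcal C\varphi&=2\xi e_1+2\eta e_4+4\bar G\eta e_1-3G\xi e_4 .
\end{aligned}
$$

By (4.2), the quadratic parts of $\dot y$ and $\dot x$ are $3iG\xi e_4$ and $4i\bar G\eta e_1-5iG\xi e_4$.

Consequently, after modifying $\xi$ and $\eta$ by $O(\varepsilon^3)$,

$$
\dot\xi=2i\xi+4i\bar G\eta+O(\varepsilon^5),\qquad \dot\eta=2i\eta-2iG\xi+O(\varepsilon^5).
$$

By (8.1) we may freeze $G$ at its initial value. The eigenvalues of this system are $2i\pm2\sqrt2|G|$. Thus for a suitable $\beta$ with $|\beta|=\sqrt2$, the function $\phi=\xi+\beta\eta$ satisfies

$$
\phi'=(2i\omega_1\varepsilon^{-2}+\lambda\varepsilon)\phi+O(\varepsilon^3),\qquad \phi(0)=M\varepsilon^2+O(\varepsilon^3).
$$

It follows that $|\phi(t)|\ge(M-C)\varepsilon^2e^{\lambda\varepsilon t}$. It suffices to take $M$ large. ∎

## 9 Proof of the normal form and of Theorem 2.1

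### 9.1 Symmetrization

In this subsection there is one cavity, and $\Theta=(U,\mathcal G,\mathcal H)$ is a free variable close to $0$.

We call *expression* a function built from $y,x,Dy,Dx,Z,e_{\pm1}$ and the scalars $\rho^{\pm1},\ell$ by sums, products, conjugations, exponentials, projections $\mathbb P_\pm$, means, and substitutions of $Z$ in $\mathcal G$, $\mathcal H$ or their derivatives. An expression is analytic from $\mathcal X^n\times\mathcal O^2$ to $H^{n-1}$ for $n\ge2$. The functions in (4.1), as well as $Dq$ and the two components of $\mathcal N$, are expressions.

An *$H^n$-remainder* is an analytic map from a neighbourhood of $0$ in $\mathcal X^{s-1}\times\mathcal O^2$ to $H^n$. A *coefficient* is an $H^{s-n_0}$-remainder, where $n_0$ is an absolute constant which may be increased finitely many times. The number $s_0$ is chosen large with respect to its final value.

**Lemma 9.1.** *Let $f$ be an expression and $n\le s$. Up to an $H^1$-remainder, $D^nf$ is a combination with coefficients of the $D^ly,D^lx,D^l\bar y,D^l\bar x$ for $s-1\le l\le n+1$. In this expansion, $\mathbb P_+$ keeps the terms in $y,x$ and deletes those in $\bar y,\bar x$, and $\mathbb P_-$ does the opposite.*

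*Proof.* For $n\le s-3$, $D^nf$ is itself a remainder. The statement is clear for $y,x,Dy,Dx$. It is preserved by products and compositions. Indeed, in the formulas of Leibniz and Faà di Bruno at most one factor carries $s-2$ derivatives or more, and the other factors are then coefficients. It holds for $Z$ because $DZ=-\rho e_{-1}e^y$. The assertion on the projections follows from

$$
\|(1-\mathbb P_+)(a\,\mathbb P_+g)\|_{H^1}\lesssim\|a\|_{H^4}\|g\|_{H^{-2}}
$$

and from the conjugate inequality. ∎

Let us identify the leading terms, writing $\simeq$ for equality up to remainders and terms with $l=s-1$. We set

$$
\mathsf p:=V/\overline{Z'},\qquad \mathsf a:=Ae^{-x-y}.
$$

Since $D^sZ\simeq0$, we have $D^sq\simeq\bar{\mathsf p}D^s\bar x-qD^sy$. Therefore

$$
D^sb\simeq\mathsf pD^sx+\bar{\mathsf p}D^s\bar x .
$$

In the same way, the terms with $l=s+1$ in $D^{s+1}\mathcal Cq$ are $-qD^{s+1}y-\mathsf pD^{s+1}x$. As $\mathcal Cq=q-b$, the terms with $l=s+1$ in $D^s\dot y$ are

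$$
ibD^{s+1}y+i\mathsf pD^{s+1}x .
$$

Next, $D^s\mathbb P_-\varphi$ is $\simeq$ a multiple of $D^s\bar x$. So $D^sA$ is $\simeq$ a combination of $D^sx$ and $D^s\bar x$. Since

$$
\dot x=i\,\mathbb P_+\big[b(1+Dx)+i\Sigma/V-Ae^{-x-y}\big],
$$

we obtain, for some coefficient $a$,

$$
D^s\dot x\simeq ibD^{s+1}x+i\mathsf aD^sy+aD^sx .
$$

We now introduce $Y=D^sy$ and $X=D^{s+1/2}x$, which belong to $H^{-1}$ when $U\in\mathcal X^{s-1}$. We use the following consequence of Taylor's formula for $n\mapsto n^\theta$. On functions with only positive modes, the operator

$$
g\mapsto D^\theta\mathbb P_+(ag)-\mathbb P_+\big(aD^\theta g+\theta(Da)D^{\theta-1}g\big) \tag{9.1}
$$

has order $\theta-2$. In the Sobolev spaces used here, its norm is controlled by a number of derivatives of $a$ which is independent of $s$.

We call *admissible* the sum of an $L^2$-remainder and of projected terms $(a+a'D^{-1/2})Y$ and $(a+a'D^{-1/2})X$, where $a,a'$ are coefficients. Note that an operator of order $-1$ applied to $Y$ or $X$ produces an $L^2$-remainder. Modulo admissible terms we have found

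$$
\dot Y=\mathbb P_+\big[ibDY+i\mathsf pD^{1/2}X\big],\qquad \dot X=\mathbb P_+\big[ibDX+i\mathsf aD^{1/2}Y\big].
$$

The key point is that $\mathsf p\mathsf a=A/|Z'|^2$ is real and close to $1$. Let $\mu=\sqrt{\mathsf p/\mathsf a}$ and $\mathsf c=\sqrt{\mathsf p\mathsf a}$, so that $\mathsf c=\mu\mathsf a=\mathsf p/\mu$. We define

$$
\check v:=\Pi\big(Y+D^{-1/2}X+\mu X,\ \ Y+D^{-1/2}X-\mu X\big). \tag{9.2}
$$

Then $\check v=\mathcal LU+O(\|\Theta\|\|U\|)$. By the inverse function theorem, $U\mapsto\check v$ is an analytic change of variables near $0$. This holds from $\mathcal X^s$ to $\mathcal Y^0$ and from $\mathcal X^{s-1}$ to $\mathcal Y^{-1}$, with analytic dependence on $(\mathcal G,\mathcal H)$. Up to smoothing terms,

$$
X=\mathbb P_+\frac{\check v^+-\check v^-}{2\mu},\qquad Y=\frac{\check v^++\check v^-}2-D^{-1/2}X .
$$

We differentiate (9.2) in time and commute by means of (9.1). The function $\partial_U\mu\cdot\mathcal N$ is a coefficient. Modulo admissible terms we get

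$$
\dot{\check v}=\Pi\big[ibD+i\mathsf c\,\varsigma D^{1/2}\big]\check v+\mathcal E,\qquad \mathcal E:=\Pi\big[(\partial_{\mathcal G}\mu\cdot\dot{\mathcal G}+\partial_{\mathcal H}\mu\cdot\dot{\mathcal H})(X,-X)\big].
$$

We express the admissible terms as functions of $\check\Theta=(\check v,\mathcal G,\mathcal H)$. The linear part of the resulting equation is known from (4.4). Separating it from the rest, we arrive at

$$
\dot{\check v}=i\Lambda\check v+\Pi\operatorname{Op}(\mathbf c(\check\Theta))\check v+\mathcal L\,d\mathcal N(0)(0,\mathcal G,\mathcal H)+R(\check\Theta)+\mathcal E . \tag{9.3}
$$

Here $\mathbf c$ and $R$ are analytic from $\mathcal Y^{-1}\times\mathcal O^2$ to $\mathcal W$ and $\mathcal Y^0$, and they vanish at $0$ to the orders $1$ and $2$. By averaging over the rotations we may assume that they are equivariant.

Finally, let $\mathcal G=\mathcal H=0$. Then $-i\mathcal N$ and the map (9.2) commute with the conjugation of all Fourier coefficients, since all the operations which define them do. Hence in this case the vector field in (9.3) has purely imaginary Taylor coefficients.

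### 9.2 Proof of Theorem 2.1

By Lemma 5.1, the fields $\mathcal G_j,\mathcal H_j$ and their time derivatives are small analytic functions of $h$ and of $U\in(\mathcal X^3)^N$. So $(h,U)\mapsto(h,\check v)$ is a change of variables at both levels of regularity. By (9.3) the system becomes

$$
\partial_\tau h=F(h,\check v),\qquad \partial_\tau\check v_j=\Pi\operatorname{Op}(\mathbf c_j(h,\check v))\check v_j+R_j(h,\check v).
$$

The maps $F$, $\mathbf c_j$ and $R_j$ take values in $\mathbb C^N$, $\mathcal W$ and $\mathcal Y^0$. They are bounded and Lipschitz when $h$ is separated and $\check v$ is small in $\mathcal Y^{-1}$.

Since $c_1$ and $c_{1/2}$ are real, a commutation gives

$$
|\operatorname{Re}\langle\Pi\operatorname{Op}(\mathbf c)w,w\rangle_{\mathcal Y^n}|\lesssim\|\mathbf c\|_{\mathcal W}\|w\|^2_{\mathcal Y^n},\qquad n=-1,0,1.
$$

With $n=0$, the Fourier–Galerkin approximations are bounded in $\mathcal Y^0$ on a common time interval. Their derivatives are bounded in $\mathcal Y^{-1}$, so Ascoli's theorem provides a solution. With $n=-1$ we get uniqueness.

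The same estimates show that the linear equation with given coefficients is well posed in $\mathcal Y^0$ and in $\mathcal Y^1$. Hence its solutions in $\mathcal Y^0$ are uniform limits of solutions in $\mathcal Y^1$ with smoothed data and sources. In particular $\check v\in C(\mathcal Y^0)$. The time of existence is uniform as long as the state stays away from the boundary of the allowed set, which gives the continuation criterion. ∎

### 9.3 End of the proof of the normal form

Let $f_j:=\mathcal L\,d\mathcal N(0)(0,\mathcal G_j^0,\mathcal H_j^0)$. By (4.4), this function of $(\varepsilon,h)$ is $O(\varepsilon^2)$ in $\mathcal Y^1$, together with its derivatives in $h$. We define the slow response and its corrector by

$$
v_j^1:=i\Lambda^{-1}f_j,\qquad v_j^*:=v_j^1+(i\Lambda)^{-1}\frac{\varepsilon^2}{\omega_j}\,\partial_hv_j^1\cdot K(h).
$$

By (5.2),

$$
\dot v_j^*=i\Lambda v_j^*+f_j+O(\varepsilon^3\delta).
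$$

Moreover $v_j^*=\bar S_j\chi e_2+O(\varepsilon^3)$ in $\mathcal Y^1$, for a fixed $\chi\in\mathbb C^2$. The modulated unknown is

$$
v_j:=\check v_j-v_j^* .
$$

It satisfies $\|v_j-\mathcal LU_j\|\lesssim\varepsilon^2+\delta^2$ and $a_j=2\xi_j+O(\delta^2+\varepsilon^3)$. By Lemma 5.1,

$$
\check\Theta_j=(v_j+\bar S_j\chi e_2,\ S_j\zeta,\ 0)+O(\varepsilon^3+\varepsilon^2\delta). \tag{9.4}
$$

We now examine the terms of (9.3).

- By (9.4) and Taylor's formula, $\mathbf c(\check\Theta_j)=\mathbf c^{(1)}(p_j)+\mathbf c^{(2)}(v_j)+O(\varepsilon^3+\varepsilon^2\delta)$. Here $\mathbf c^{(1)}(p)=d\mathbf c(0)(v+\bar S\chi e_2,S\zeta,0)$, and $\mathbf c^{(2)}$ is the nonlinear part of $\mathbf c(\cdot,0,0)$.
- The term $\Pi\operatorname{Op}(\mathbf c(\check\Theta_j))v_j^*$ equals $\Pi\operatorname{Op}(\mathbf c^{(1)}(p_j))(\bar S_j\chi e_2)+O(\mathfrak e)$. We put this quadratic term in $Q$.
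- By (9.4), $R(\check\Theta_j)$ is the sum of a quadratic term in $p_j$, which we put in $Q$, of $R_3(v_j)$ and of $O(\mathfrak e)$. Here $R_3$ is the part of order at least three of $R(\cdot,0,0)$.
- By (4.4), a constant field $\mathcal H=\mathsf h_0$ contributes $2i\bar{\mathsf h}_0\mathbf e$. So by (5.3) and (5.4), the linear forcing equals $f_j-\bar S_j\bar a_j\mathbf e+J_j\mathbf e+O(\mathfrak e)$. We put the second term in $Q$.
- Since $\dot{\mathcal G}_j=\mathcal H_j-\mathcal H_j(0)$ and $\dot{\mathcal H}_j$ are $O(\varepsilon^3+\varepsilon^2\delta)$, we have $\mathcal E=O(\mathfrak e)$.

Subtracting the equation for $v_j^*$ gives (6.1). The vector field $\mathfrak X$ is that of (9.3) for $\mathcal G=\mathcal H=0$, so its Taylor coefficients are purely imaginary. This proves Proposition 6.1. ∎
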